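\documentclass[11pt]{amsart}
\usepackage{amssymb,mathrsfs}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\bC}{\mathbf C}
\newcommand{\cL}{\mathcal L}
\newcommand{\cG}{\mathcal G}
\newcommand{\cM}{\mathcal M}
\newcommand{\cF}{\mathcal F}
\newcommand{\cN}{\mathcal N}
\newcommand{\cD}{\mathcal D}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sym}{sym}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Res}{Res}

\title[An inverse problem for anisotropic nonlinear elastic waves]{Global uniqueness in an inverse problem for the anisotropic nonlinear elastic wave equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that small waves, generated and observed in an arbitrarily small open set, determine the density, the stiffness tensor and all higher order elastic constants of every smooth hyperelastic body. There is no assumption on material symmetry, on the rays, on the multiplicity of the wave speeds or on the nonlinearity, and no genericity assumption. The proof combines higher order linearization with a rigidity theorem for the interaction coefficients of plane waves.
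\end{abstract}
\maketitle

\section{Introduction}

Let a hyperelastic body occupy a bounded connected open set $\Omega\subset\R^3$ with smooth boundary. Its displacement $u$ solves
\begin{equation}\label{eq}
\begin{split}
&\rho\,\partial_t^2u-\nabla\cdot D_UW(x,\nabla u)=f\quad\text{in }(0,T)\times\Omega,\\
&u=g\quad\text{on }(0,T)\times\partial\Omega,\\
&u=\partial_tu=0\quad\text{at }t=0.
\end{split}
\end{equation}
The density $\rho$ is smooth and positive on $\overline\Omega$. The stored energy is frame indifferent and the body is stress free at rest, so that
\[
W(x,U)=\Psi\Big(x,\tfrac12(U+U^T+U^TU)\Big),\qquad \Psi(x,e)=\tfrac12\bC(x)e:e+O(|e|^3),
\]
with $\Psi$ smooth near $\overline\Omega\times\{0\}$. The stiffness tensor $\bC(x)$ is positive definite on symmetric matrices. We call such a pair $(\rho,W)$ a \emph{material}. It has $21$ second order elastic constants, $56$ third order constants, and so on, all depending on $x$. The isotropic model of \cite{dHUW,UZ21} is
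\begin{equation}\label{iso}
\Psi=\tfrac\lambda2(\tr e)^2+\mu\tr e^2+\tfrac{\mathscr A}3\tr e^3+\mathscr B\tr e\tr e^2+\tfrac{\mathscr C}3(\tr e)^3+O(|e|^4).
\end{equation}

For fixed $T$ and small smooth data vanishing near $t=0$, problem \eqref{eq} is well posed \cite{DH,dHUW}. Let $\Omega_0\subset\Omega$ and $\Upsilon\subset\partial\Omega$ be nonempty open sets. The \emph{source-to-solution map} and the \emph{displacement-to-traction map} are
\begin{align*}
L&:f\mapsto u|_{(0,T)\times\Omega_0},&&f\in C_0^\infty((0,T)\times\Omega_0),\quad g=0,\\
\Lambda&:g\mapsto D_UW(x,\nabla u)\nu|_{(0,T)\times\Upsilon},&&g\in C_0^\infty((0,T)\times\Upsilon),\quad f=0,
\end{align*}
where $\nu$ is the unit normal. We write $L_1=L_2$ if $L_1(\epsilon f)=L_2(\epsilon f)$ for every $T$, every $f$ and all small $\epsilon$, and similarly for $\Lambda$. The inverse problem is to recover the material from one of these maps.

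Most earlier work is isotropic. De Hoop, Uhlmann and Wang \cite{dHUW} recovered $\mathscr A$ and $\mathscr B$ from the interaction of two waves. Uhlmann and Zhai \cite{UZ21,UZ24} recovered all six parameters when the boundary is strictly convex and both wave speeds are free of conjugate points or admit a convex foliation. In \cite{UZ26} they treated non-trapping speeds, assuming $\lambda+3\mu+\mathscr A+2\mathscr B\ne0$ and, for $\mathscr C$, one more condition. For the linear isotropic equation with full boundary data, geometric conditions were recently removed in \cite{DDDZ}, following the solution of the static problem in \cite{OAI}.

For anisotropic media the known results concern the linear equation. They cover piecewise homogeneous media \cite{CNO}, piecewise analytic media with symmetries \cite{dHNZ}, a linearized problem \cite{LMOSZ}, and the boundary values of generic media \cite{ISSW}. Interior uniqueness for smooth coefficients is described in \cite{ISSW} as a conjecture even in the generic case. There are two basic obstacles. The wave speeds cross, so geometrical optics breaks down. Also, no general unique continuation theorem is available for the system, and for higher order elliptic equations with smooth coefficients this property can fail \cite{Pl}.

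Our main result solves the nonlinear problem for all materials.

\begin{theorem}\label{main}
Let $(\rho_1,W_1)$ and $(\rho_2,W_2)$ be materials with $L_1=L_2$. Then
\[
\rho_1(x)=\rho_2(x),\qquad D_U^jW_1(x,0)=D_U^jW_2(x,0)\qquad\text{for all }x\in\overline\Omega,\ j\ge2 .
\]
In particular, energies that are analytic in the strain coincide near zero strain.
\end{theorem}

\begin{corollary}\label{cor}
The same conclusion holds if $\Lambda_1=\Lambda_2$ and the densities and elastic constants of the two materials agree to infinite order at $\Upsilon$.
\end{corollary}

\begin{remark}
We use measurements of arbitrary duration and linearizations of arbitrary order. We do not claim that the linear data alone determine $\bC$, and we do not prove boundary determination, which is why Corollary \ref{cor} has a hypothesis at $\Upsilon$.
\end{remark}

The proof enlarges, one small cap at a time, a set on which the two materials and their data agree. At least one wave speed is always simple in generic directions. Four pulses with this speed meet at a point and read off the interaction of any other waves there, even if those waves have no geometrical optics description. Frame indifference forces enough interaction coefficients to be nonzero, and we show that they determine a perturbation of the material up to explicit gauges. The same argument, applied to a weak background wave, replaces unique continuation for the linear system.

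Higher order linearization and the localization by four waves come from Kurylev, Lassas and Uhlmann \cite{KLU}. Algebraic geometry was applied to slowness surfaces in \cite{dHILV}. Tree amplitudes and their factorization at poles are standard in field theory \cite{EH}, and the degenerate resonances that we must exclude are related to those of \cite{ZS}. The passage from a linearized estimate to uniqueness by interpolation follows \cite{SU}, and the use of a transport equation to fix the density is as in \cite{UZ24}.

Section \ref{s:lin} contains the linearization. Section \ref{s:plane} studies interactions of plane waves, and Section \ref{s:rigid} proves their rigidity. In Section \ref{s:waves} we construct high frequency solutions and insert them in the integral identity. Theorem \ref{main} is proved in Section \ref{s:proof}.

\section{Higher order linearization}\label{s:lin}

Write $z=(t,x)$, let $\partial u$ be the space-time gradient, and put $\cL=W-\frac\rho2|\partial_tu|^2$. Derivatives $D^j\cL$ with $j\ge2$ are taken at $\partial u=0$. The linearized operator is $Pu=-\Div_zD^2\cL[\partial u,\cdot]$. For $f=\sum\epsilon_lf_l$, let $u_A$ be the coefficient of $\prod_{l\in A}\epsilon_l$ in the solution. Then $Pu_l=f_l$, and for $|A|\ge2$
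\begin{equation}\label{rec}
Pu_A=\Div_zS_A,\qquad S_A=\sum D^{k+1}\cL[\partial u_{A_1},\dots,\partial u_{A_k},\,\cdot\,],
\end{equation}
the sum being over partitions of $A$ into $k\ge2$ parts. If $v$ is the backward solution of $Pv=f_0$, then
\begin{equation}\label{pair}
\int f_0\cdot u_A\,dz=-\int S_A:\partial v\,dz .
\end{equation}
By multilinearity we may use complex sources.

We say that \emph{the data agree on} an open set $E\subset\Omega$ if all $u_A$ of the two materials agree on $\R\times E$ for sources in $C_0^\infty(\R\times E)$. We say that \emph{the materials agree on} $E$ if the conclusion of Theorem \ref{main} holds there. The only hypothesis we shall use is that the data agree on $\Omega_0$.

Put $F=I+U$, and let $\cN$ be the span of $1$, $\det F$ and the entries of $F$ and $\operatorname{cof}F$. This is the space of null Lagrangians, or equivalently of rank-one affine functions \cite{Ball}. Its rotation invariant elements are $c_0+c_1\det F$.

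\begin{lemma}\label{start}
If the data agree on $E$, then the materials agree on $E$.
\end{lemma}
\begin{proof}
For $u\in C_0^\infty(\R\times E)$, the function $\epsilon u$ solves the first equation with a source supported in $\R\times E$. It therefore solves the second with the same source, to all orders in $\epsilon$. Comparing second derivatives of $u$, we see that $\rho_1=\rho_2$ and that the Taylor series of $(W_1-W_2)(x,\cdot)$ is rank-one affine. It is rotation invariant and $O(|U|^2)$, hence zero.
\end{proof}

\begin{lemma}\label{recip}
Let $E_0,\dots,E_j\subset\Omega$ be open. The property that $u_{\{1,\dots,j\}}$ is the same on $\R\times E_0$ for both materials, whenever $f_l\in C_0^\infty(\R\times E_l)$, is invariant under permutations of $E_0,\dots,E_j$.
\end{lemma}
\begin{proof}
The multilinear responses are causal, invariant under time translation and polynomially bounded in time. By the Laplace transform, it is equivalent to use sources $e^{s_lt}f_l(x)$ with $\Re s_l>0$. Then \eqref{rec} is solved by the Dirichlet resolvent $(\rho s^2-\nabla\cdot\bC\nabla)^{-1}$, which is symmetric, and even and meromorphic in $s$. The pairing of the response with $f_0(x)$ is a sum over all trees with leaves $0,\dots,j$, with a resolvent on each edge. With $s_0=-\sum s_l$, this sum is meromorphic and symmetric in the pairs $(s_l,f_l)$.
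\end{proof}

\begin{proof}[Proof of Corollary \ref{cor} from Theorem \ref{main}]
Enlarge $\Omega$ by a small bump $\Omega_0$ attached along a compact part of $\Upsilon$, and extend all coefficients of both materials to it in the same way. Take a formal solution for the first material with source in $\Omega_0$. Replace it in $\Omega$ by the formal solution for the second material with the same boundary values. The tractions match because $\Lambda_1=\Lambda_2$, so we obtain the solution for the second material. Thus the data agree on $\Omega_0$.
\end{proof}

\section{Interactions of plane waves}\label{s:plane}

In this section and the next, the coefficients are constant. Dot products are complex bilinear, and $a\odot\xi=\sym(a\otimes\xi)$. The word \emph{generic} refers only to wave vectors and means outside a proper algebraic subset.

Define the symmetric matrix $\Gamma(\xi)$ by
\[
a\cdot\Gamma(\xi)a=\rho^{-1}\bC(a\odot\xi):(a\odot\xi),
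\]
and let $\Gamma(\xi,\eta)$ be its polarization. This form is symmetric in $a$ and $\xi$, and it determines $\bC$. The symbol of $P$ at $\zeta=(\tau,\xi)$ is $P(\zeta)=\rho(\Gamma(\xi)-\tau^2)$. Put $\cG=D^3W(0)$. Frame indifference gives $DW(U)[JF]=0$ for skew $J$. Differentiating twice, we get
\begin{equation}\label{ward}
\cG(a\otimes k,\,J,\,b\otimes k)=\rho\,b\cdot[J,\Gamma(k)]a .
\end{equation}

\subsection{The characteristic variety}
Put $e_*=\bC^{-1}I$ and $\bC_0e=2e-(\tr e)I$. Call a real unit vector $n$ \emph{degenerate} if $\Gamma(n,\xi)$ is a scalar matrix for all $\xi$.

\begin{lemma}\label{convex}
\textup{(i)} $\Gamma$ is not scalar on any two-dimensional complex cone.

\textup{(ii)} Up to sign there is at most one degenerate $n$. For such $n$ we have $\bC(a\odot n)=c\,\bC_0(a\odot n)$ for all $a$, with $c>0$. Moreover $e_*n=\varepsilon_3n$, and the other eigenvalues of $e_*$ satisfy
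\[
c(\varepsilon_3-\varepsilon_1-\varepsilon_2)=1,\qquad\varepsilon_1+\varepsilon_2>0 .
\]
\end{lemma}
\begin{proof}
Take $\rho=1$. If (i) fails, the entries of the trace-free part of $\Gamma$ have a common real factor. So this part vanishes on a real plane, or is a quadratic form times a constant matrix. In the first case the symmetry gives $a\cdot\Gamma(\xi)a=c|a|^2|\xi|^2$ on that plane. Then $\bC e:e=c\,\bC_0e:e=0$ for the projection $e$ onto the plane, which is impossible. In the second case the symmetry gives $a\cdot\Gamma(\xi)a=\sum m_{ij}\xi_i^2a_j^2$ in suitable axes, where $m$ is symmetric, has positive entries and has rank at most two. If $my=0$ and $e=\operatorname{diag}(|y_i|)$, then
\[
\bC e:e=\sum m_{ii}y_i^2-\sum_{i\ne j}m_{ij}|y_iy_j|\le y\cdot my=0,
\]
again a contradiction.

Uniqueness in (ii) follows from (i). The symmetry forces $\Gamma(n,\xi)=c(n\cdot\xi)I$, and polarization gives the formula for $\bC(a\odot n)$. Pairing it with $e_*$ gives $n=c(2e_*n-(\tr e_*)n)$. Finally, $e=e_*-c^{-1}n\otimes n$ satisfies $\bC e=2(I-n\otimes n)$, so $2(\varepsilon_1+\varepsilon_2)=\bC e:e>0$.
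\end{proof}

In particular, $\Gamma(\xi)$ does not stay in $\operatorname{span}(I,vv^T)$ for a fixed vector $v$.

Let $Z=\{\det P=0\}\subset\C^4$ and $K(\zeta)=\ker P(\zeta)$. For real $\xi\neq0$ the roots $\tau$ are real and nonzero. Hence each irreducible component of $Z$ is a real cone of even degree, with roots of both signs over every such $\xi$, and open sets of its smooth real points are Zariski dense. For generic complex $\xi$, the matrix $\Gamma(\xi)$ is diagonalizable with locally holomorphic eigenvalues and projections.

\begin{lemma}\label{geom}
\textup{(i)} $Z$ contains no real two-dimensional subspace and no hyperplane. No component of $Z$ is a cylinder, and no nonzero translate of a component lies in $Z$.

\textup{(ii)} The generic fibres of the Gauss map $\zeta\mapsto T_\zeta Z$ are the lines $\C\zeta$.

\textup{(iii)} If $\Sigma_1,\Sigma_2\subset\C^4$ are germs of surfaces and $\Sigma_1+\Sigma_2\subset Z$, then they are parallel planes.
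\end{lemma}
\begin{proof}
A real two-dimensional subspace meets $\tau=0$, so it cannot lie in $Z$. A hyperplane contains such a subspace. So does a real cone in $Z$ that is a cylinder, since it is then a cylinder in a real direction. A translate of a component that lies in $Z$ is a cone, hence is the component itself, which is then a cylinder. This proves (i).

Generic fibres of the Gauss map are linear spaces \cite{FP}. They are real at real points, so (ii) follows from (i).

For (iii), suppose that $T_x\Sigma_1\ne T_y\Sigma_2$ for generic $x,y$. Then $x+y$ is a generic point of $Z$. For fixed $x$, the hyperplanes $T_{x+y}Z$ contain $T_x\Sigma_1$, so they depend on at most one parameter. By (ii), $x+\Sigma_2$ is a piece of a cone, that is, $x+y\in T_y\Sigma_2$. Varying $x$ gives $T_x\Sigma_1=T_y\Sigma_2$, a contradiction.
\end{proof}

\subsection{Interaction of three waves}
Let $\mathcal R=\{(\zeta_1,\zeta_2,\zeta_3)\in Z^3:\sum\zeta_i=0\}$. We call the $\zeta_i$ \emph{legs}. By Lemma \ref{geom}(i), the fibres of $\mathcal R$ over a nonzero leg are surfaces, which we call \emph{resonance surfaces}. So every component of $\mathcal R$ has dimension five, and each leg of a generic triple is a generic point of $Z$. By Lemma \ref{geom}(ii), the tangent hyperplanes at the three legs of a generic triple are distinct.

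For $\xi_1+\xi_2+\xi_3=0$, regard $\cG(a_1\otimes\xi_1,a_2\otimes\xi_2,a_3\otimes\xi_3)$ as a trilinear form in the $a_i$. A trilinear form \emph{vanishes on shell} if it vanishes on $K(\zeta_1)\times K(\zeta_2)\times K(\zeta_3)$ at generic triples. Put
\[
q(x,y,w)=x^2+y^2+w^2-2(xy+yw+wx),\qquad Q=q(\Gamma(\xi_1),\Gamma(\xi_2),\Gamma(\xi_3)),
\]
where $\Gamma(\xi_i)$ acts on the $i$th argument.

\begin{lemma}\label{divide}
If a trilinear form $\mathcal T$ is rational in $(\xi_1,\xi_2,\xi_3)$ and vanishes on shell, then $Q^{-1}\mathcal T$ has no poles other than those of $\mathcal T$. The same holds with one generic leg fixed.
\end{lemma}
\begin{proof}
An eigenvalue $q(\tau_1^2,\tau_2^2,\tau_3^2)$ of $Q$ is the product of the four numbers $\tau_1\pm\tau_2\pm\tau_3$. At a generic triple it has a simple zero, because the tangent hyperplanes are distinct. The corresponding component of $\mathcal T$ vanishes there.
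\end{proof}

If $Z$ is irreducible, put $Z_0=Z$. Otherwise the factors of $\det P$ have degrees $(2,4)$ or $(2,2,2)$, and they are not all equal. Hence one of them is a simple quadric that is even in $\tau$. Call it $Z_0=\{\tau^2=\lambda_0(\xi)\}$. In both cases $\dim K=1$ generically on $Z_0$. A component of $\mathcal R$ is \emph{good} if $\cG$ does not vanish on shell on it, one leg is on $Z_0$, and, in the reducible case, some leg is not on $Z_0$.

\begin{lemma}\label{good}
For generic $\zeta\in Z$ and every nonzero $a\in K(\zeta)$, there is a generic triple $(\zeta,\zeta_2,\zeta_3)$ on a good component such that $\cG(a,\cdot,\cdot)\ne0$ on $K(\zeta_2)\times K(\zeta_3)$. The generic resonance surfaces of a good component are not planes.
\end{lemma}
\begin{proof}
Let $Z$ be irreducible. If $\cG$ vanished on shell, $Q^{-1}\cG$ would be a polynomial of degree $-1$, hence zero. Letting $\xi_2\to0$ and using \eqref{ward}, we would find that $\Gamma$ is scalar.

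Let $Z$ be reducible. It suffices to treat $\zeta=(\tau,k)\notin Z_0$, since the leg on $Z_0$ of a good triple is generic. The adjugate of $\Gamma-\lambda_0$ is symmetric, of rank one and of degree four. So $\lambda_0$ has a homogeneous polynomial eigenvector $d(\xi)$ with coprime entries, of degree $j\le2$. Define a vector $R(\eta)$ by
\[
b\cdot R(\eta)=\cG\big(a\otimes k,\ b\otimes\eta,\ d(\eta+k)\otimes(\eta+k)\big).
\]
If the assertion fails, the proof of Lemma \ref{divide} shows that
\[
G(\eta)=q\big(\tau^2,\Gamma(\eta),\lambda_0(\eta+k)\big)^{-1}R(\eta)
\]
is a polynomial. Along a generic ray, the eigenvalue of $q$ on $d(\eta)$ has the nonzero leading term $(k\cdot\nabla\lambda_0)^2-4\tau^2\lambda_0$, of degree two. The other eigenvalues grow like $|\eta|^4$. Hence $\deg G\le j$ and $\deg(G\times d)\le2j-2$. It follows that $G=g\,d+g_0$, with a constant $g$ and a constant vector $g_0$ that is zero unless $j=2$.

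On the line $\eta=-tk$, the vector $R$ vanishes to order $j+1$ at $t=1$. At that point the eigenvalue of $q$ on $d(k)$ is $(\tau^2-\lambda_0(k))^2\neq0$, and the others vanish to order at most two. If $j\le1$, this gives $g=0$. If $j=2$, it gives first $G(-tk)=g(t^2-1)d(k)$, and then $g=0$ and $g_0=0$. So $R=0$. Its linear term at $\eta=0$, together with \eqref{ward}, gives $d(k)\cdot Ja=0$ for all skew $J$. Thus $a$ is parallel to $d(k)$, which is false.

Finally, a plane in $Z$ passes through $0$, since $Z$ contains no hyperplane. If a generic resonance surface were a plane, all three legs would lie in it. They would then lie on one component of $Z$, and this component would be projectively ruled. In the reducible case this contradicts the definition of a good component. In the irreducible case, a generic real point would lie on a nonreal line and on its conjugate. A doubly ruled surface has degree at most two, whereas $Z$ has degree six.
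\end{proof}

\subsection{Interaction of many waves}
For $\sum\zeta_l=0$ and $a_l\in\C^3$, let $\cM_j(\zeta_1,a_1;\dots;\zeta_j,a_j)$ be the value of $S_A:\partial v$ obtained by inserting the plane waves $a_le^{\zeta_l\cdot z}$ in \eqref{rec}, one of them playing the role of $v$. This \emph{amplitude} is a sum over trees with $j$ leaves. Each vertex carries a derivative of $\cL$, and each internal edge carries $P(\zeta_A)^{-1}$, where $\zeta_A=\sum_{l\in A}\zeta_l$ and $A$ is the set of leaves on one side. It is symmetric in all legs. We call $(\zeta_1,\dots,\zeta_j)$ \emph{admissible} if the legs are generic points of $Z$, the tangent hyperplanes at $\zeta_1$ and $\zeta_2$ differ, and $\zeta_A\notin Z$ for $2\le|A|\le j-2$.

Fix a real basis $\omega_1,\dots,\omega_4$ of $\C^4$ and vectors $b_1,\dots,b_4$, called the \emph{references}. For $j\ge2$ define the \emph{form factor}
\[
\cF(\zeta_1,a_1;\dots;\zeta_j,a_j)=\cM_{j+4}(c_1\omega_1,b_1;\dots;c_4\omega_4,b_4;\zeta_1,a_1;\dots;\zeta_j,a_j),
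\]
where $\sum c_i\omega_i=-\sum\zeta_l$. The legs $\zeta_l$ are now independent, and we call them \emph{free}.

\begin{lemma}\label{edges}
For generic free legs on $Z$, no internal edge of $\cF$ has its momentum on $Z$. If one free leg $I$ is replaced by $\zeta_2,\dots,\zeta_j$, where $(-I,\zeta_2,\dots,\zeta_j)$ is admissible, and the other free legs are generic, then $I$ is the only internal momentum on $Z$.
\end{lemma}
\begin{proof}
After passing to a complement, each internal momentum is $\zeta_A-\pi(\sum\zeta_l)$. Here $A$ is a set of free legs and $\pi$ is a coordinate projection, in the basis $\omega_i$, of rank at most two. By Lemma \ref{geom}(i), a real projection of rank two or three maps each component of $Z$ densely into its range, and no translate of this range lies in $Z$. The same lemma excludes a nonzero translate of a component.

So the momentum is off $Z$ if $A$ contains an unconstrained leg, or if $\pi$ has rank two. This proves the first assertion, and also the second when $A$ contains all or none of $\zeta_2,\dots,\zeta_j$. There remains $\zeta_A$ or $\zeta_A+c\,\omega_i$, where $A$ is a proper part of these legs and $c$ is generic. If $|A|\ge2$, use admissibility. If $|A|=1$, use that no component is a cylinder.
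\end{proof}

Thus, as $\zeta_2+\dots+\zeta_j$ crosses $Z$ at $I$, the form factor has at most a simple pole. Up to a nonzero factor, its residue is the contraction over $K(I)$ of $\cF(I,\cdot\,;\dots)$ with $\cM_j(-I,\cdot\,;\zeta_2,a_2;\dots)$.

\begin{lemma}\label{nonzero}
There is $n_0$ with the following property. Take generic real $\omega_i\in Z_0$ and nonzero $b_i\in K(\omega_i)$. Then for generic $\zeta\in Z$ and every nonzero $a\in K(\zeta)$, some form factor $\cF(\zeta,a;\dots)$ with at most $n_0$ free legs, with $\zeta_l\in Z$ and $a_l\in K(\zeta_l)$, is nonzero.
\end{lemma}
\begin{proof}
By Lemma \ref{good} and the residue formula, it is enough to treat $\zeta\in Z_0$.

Start with a good triple, and repeatedly split a leg into two by means of another good triple. By Lemma \ref{good}, this can be done so that the contraction of the vertices of the resulting cubic tree stays nonzero. Splitting a leg not on $Z_0$ produces a leg on $Z_0$. We obtain a tree with five leaves on $Z_0$ and two further leaves at a common vertex.

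We claim that, for a generic configuration on this tree, $\zeta_A\notin Z$ unless $A$ is cut off by an edge. Call a set of leaves mixed if it meets both $A$ and its complement. If $A$ is not cut off by an edge, some edge has two mixed sides. Indeed, otherwise orient each edge towards its mixed side; a sink has three unmixed branches, and then $A$ is cut off by an edge. On each side of such an edge choose a vertex whose two outer branches lie in $A$ and in its complement. The splittings at these two vertices vary independently. They move $\zeta_A$ over a translate of $\pm\Sigma_1\pm\Sigma_2$, where the $\Sigma_i$ are nonplanar resonance surfaces. Lemma \ref{geom}(iii) proves the claim.

Now keep only the leaves on $Z$. At each vertex the tangent hyperplanes are distinct, so the internal momenta can be moved off $Z$ independently. The iterated residue of $\cM$ at all these poles comes from our tree alone and is nonzero. So $\cM$ is not identically zero nearby. The two further leaves can absorb any small change of the others. Hence the five leaves on $Z_0$ may be taken generic and independent, and four of them serve as references.
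\end{proof}

\section{Rigidity of the amplitudes}\label{s:rigid}

\subsection{The linearized system}
Fix a constant material and a unit vector $\nu$. Call a real characteristic covector \emph{incoming} if it is a nonzero multiple of $(\tau,\xi)$ with $\tau<0$ and $\xi$ close to $\nu$. Call it \emph{outgoing} if the same holds with $\tau>0$. Choose real references as in Lemma \ref{nonzero}, three incoming and one outgoing. Put $N=n_0+14$.

Choose $N$ small closed balls $B_l\subset\R^3$ near $\nu$, with generic centres. A \emph{leg over} $\xi\in B_l$ is a pair $(\zeta,a)$ with $\zeta=(\tau,\xi)\in Z$, $\tau<0$ and $a\in K(\zeta)$. We use form factors with between $2$ and $N-4$ free legs, taken over distinct balls. Every component of $Z$ occurs over every ball. So Lemmas \ref{edges} and \ref{nonzero} allow us to arrange the following.
\begin{itemize}
\item[(N1)] All $c_i$ are nonzero, and no internal momentum lies on $Z$.
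\item[(N2)] Each leg with $a\ne0$ occurs in a nonzero form factor whose other free legs are over centres.
\end{itemize}
By compactness, both properties persist for all nearby materials and references, even if multiple eigenvalues split. The results below apply to all of these.

Let $\delta$ be a polynomial in $\partial u$ with terms of degrees $2,\dots,N$, and let $\delta P$ be the symbol of its quadratic part. Let $\dot b_1,\dots,\dot b_4$ be vectors. We consider the following linear equations for unknown vectors $\theta(\zeta)a\in\C^3$, linear in $a$:
\begin{gather}
P(\zeta)\theta(\zeta)a+\delta P(\zeta)a=0,\label{E0}\\
\frac d{d\epsilon}\Big|_{\epsilon=0}\cF_{\cL+\epsilon\delta,\ b+\epsilon\dot b}\big(\zeta_1,a_1+\epsilon\theta a_1;\dots;\zeta_j,a_j+\epsilon\theta a_j\big)=0.\label{E1}
\end{gather}
The perturbations that we shall meet are real and have the form
\begin{equation}\label{delta}
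\delta=\delta_0+\partial_HW-D\cL(\partial u)[\partial u\,M],\qquad\delta_0=\delta W-\tfrac{\delta\rho}2|\partial_tu|^2,
\end{equation}
with only the degrees $2,\dots,N$ retained. Here $\delta W=O(|U|^2)$ is frame indifferent, $\partial_H$ is the derivative in the direction of a $3\times3$ matrix $H$, and $M$ is a $4\times4$ matrix. Call a $3\times3$ matrix \emph{conformal} if it is skew plus scalar.

\begin{proposition}\label{rigid}
Assume \eqref{E0} and \eqref{E1} for all legs over the balls.

\textup{(a)} If $\delta=0$ and $\dot b=0$, then $\theta=0$.

\textup{(b)} If $\delta$ has the form \eqref{delta} and $\dot b$ is real, then $\sym H=a\odot n+p\,e_*$ with $p\in\R$, where $n$ is degenerate or $a=0$.

\textup{(c)} If in addition $H=0$ and the time column of $M$ is zero, then $M=\operatorname{diag}(0,M')$ with $M'$ conformal. If also $M=0$, then $\delta_0=(\delta\rho/\rho)\cL$ up to degree four, and $a\cdot\theta a=0$ for every simple leg.
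\end{proposition}

\subsection{Absence of poles}
The main step is the next lemma. We write $\theta\cdot\cG$ for the sum of the three terms in which $\theta$ acts on one argument of $\cG$.

\begin{lemma}\label{poles}
Let $\theta(\xi)$ be a rational skew matrix, homogeneous of degree zero, such that $[\theta,\Gamma]$ is a polynomial. Suppose that $\mathcal T=\mathcal T_0+\theta\cdot\cG$ vanishes on shell for some polynomial $\mathcal T_0$. Then $\theta$ is constant.
\end{lemma}
\begin{proof}
If $k\neq0$ and $\Gamma(k)a=\lambda a$, define matrices $B_a(\eta)$ and $G_a(\eta)$ by
\[
c\cdot B_a(\eta)b=\cG\big(a\otimes k,\,b\otimes\eta,\,c\otimes(\eta+k)\big),\qquad q\big(\lambda,\Gamma(\eta),\Gamma(\eta+k)\big)G_a=B_a .
\]
Here $\Gamma(\eta)$ acts on the right and $\Gamma(\eta+k)$ on the left. By Lemma \ref{geom}(i), $q$ is invertible for generic $\eta$. Note the symmetry
\begin{equation}\label{flip}
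G_a(\eta)^T=G_a(-\eta-k).
\end{equation}

\emph{Step 1. If $\Gamma(k)=\lambda+vv^T$ with $v\ne0$, then $G_a$ is not a polynomial for some $a\in v^\perp$.}

Suppose that $G=G_a$ is a polynomial. Along a generic ray, an eigenvalue of $q$ either grows like $|\eta|^4$ or has leading term $(k\cdot\nabla\lambda_i)^2-4\lambda\lambda_i$, where $\lambda_i(\eta)$ is an eigenvalue of $\Gamma(\eta)$. This term is nonzero because no component of $Z$ is a cylinder. Since $B_a$ is quadratic, $G$ is constant. The terms of degree four give $[\Gamma(\eta),[\Gamma(\eta),G]]=0$, so $G$ commutes with every $\Gamma(\eta)$. The equation becomes
\[
B_a(\eta)=\big(\Delta^2+[\Gamma(\eta),\Delta]-4\lambda\Gamma(\eta)\big)G,\qquad\Delta=vv^T+2\Gamma(k,\eta).
\]
The cubic terms give $[\Gamma(\eta),\Gamma(k,\eta)]G=0$. Differentiating along $k$ gives $[\Gamma(\eta),vv^T]G=0$. The constant term gives $(v\cdot v)v^TG=0$.

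If $v^TG\ne0$, then $v\cdot v=0$ and $v$ is an eigenvector of every $\Gamma(\eta)$. Then $\Gamma(\eta)$ is scalar on the fixed real plane spanned by $\Re v$ and $\Im v$, contrary to Lemma \ref{convex}. So $v^TG=0$, and the linear term of $B_a$ vanishes. By \eqref{ward}, $v\cdot Ja=0$ for all skew $J$, so $a$ is parallel to $v$. This cannot hold for all $a\in v^\perp$.

\emph{Step 2. A pole of $\theta$ lies along a nonreal plane.}

Suppose that $\theta$ has a pole along an irreducible two-dimensional cone $\cD$. At generic $k\in\cD$, its leading coefficient is a nonzero skew matrix that commutes with $\Gamma(k)$. The symmetric matrices that commute with $v\times$ are spanned by $I$ and $vv^T$. By Lemma \ref{convex}, we therefore have $\Gamma(k)=\lambda(k)+vv^T$ with $v\ne0$, and the leading coefficient has range $v^\perp$.

By Lemma \ref{divide}, $Q^{-1}\mathcal T$ has poles only where some $\xi_i$ is a pole of $\theta$. Its leading coefficient along $\xi_1\in\cD$ gives the $G_a$ with $a\in v^\perp$. Hence these have poles only where $\eta$ or $\eta+k$ lies on one of the finitely many polar cones of $\theta$. By Step 1 and \eqref{flip}, one such cone $\cD'$ does carry a pole in $\eta$. So $q$ is singular on $\cD\times\cD'$.

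This means that two cones in $Z$, lying over $\cD$ and $\cD'$, have their sum in $Z$. By Lemma \ref{geom}(iii), they are one and the same plane. Thus $\cD=\cD'=\{\ell=0\}$ with $\ell$ linear, $\lambda(k)=\tau(k)^2$ with $\tau$ linear, and $G_a$ has poles only on $\ell(\eta)=0$. The plane $\cD$ is not real, by Lemma \ref{geom}(i). Let the real vector $n$ span $\cD\cap\overline\cD$.

If $a$ depends holomorphically on $k\in\cD$, the restriction on the poles of $G_a$ persists at every $k\ne0$. Indeed $q$ is generically invertible for each such $k$, so there is no polar divisor in $k$ alone.

\emph{Step 3. Conclusion.}

Suppose first that $\Gamma(n)$ is not scalar. Then $v^\perp$ extends holomorphically to $k=n$, where it is real. For real $a\in v^\perp$, the matrix $G_a$ is real and has poles only on a nonreal plane. So it is a polynomial, contradicting Step 1.

Suppose now that $\Gamma(n)$ is scalar. Write $(\tau(k),k)=s\zeta_0+t\zeta_1$, with $\zeta_0$ over $n$, so that $P(\zeta_0)=0$. A pencil of symmetric matrices of rank at most one has a fixed range. Hence $P(s\zeta_0+t\zeta_1)=t(\alpha s+\beta t)vv^T$ with $v$ constant. Fix $a\in v^\perp$. Then $G_a$ is a polynomial in $(s,t)$, and it is homogeneous of degree $-1$ in $(k,\eta)$.

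Let $A(y)$ be the derivative of $P$ at $\zeta_0$ in the direction $y$. Then $A(\zeta_0)=0$, $A(\zeta_1)=\alpha vv^T$, and $A(1,0)$ is a nonzero scalar. So $\det A$ is nonzero and invariant under translation by $\zeta_0$. Since no component of $Z$ is a cylinder, $A$ is generically invertible on $Z$. Let $\Gamma(\eta)b=\omega^2b$ with $\eta$ generic, and put $y_\pm=t\zeta_1+(\pm\omega,\eta)$. Then
\[
\big(sA(y_+)+P(y_+)\big)\big(sA(y_-)+P(y_-)\big)G_ab=\rho^2B_ab .
\]
The right side is quadratic in $s$, with a leading coefficient $b'$ that is independent of $t$. Therefore $G_ab$ is independent of $s$ and equals $A(y_-)^{-1}A(y_+)^{-1}b'$.

We claim that these inverses are bounded as $t\to\infty$. This is clear if $\alpha=0$. Otherwise, by the formula for the inverse of a rank-one perturbation, it suffices that $v\cdot A(y)^{-1}v\ne0$ at generic $y\in Z$. This function is invariant under translation by $\zeta_0$, so it suffices that it is not identically zero. If $v\cdot v\ne0$, take $y=(1,0)$. If $v\cdot v=0$, take $y=(1,0)+\epsilon\overline{\zeta_1}$ and use $A(\overline{\zeta_1})=\bar\alpha\bar v\bar v^T$.

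So $G_a$ is independent of $k$. By \eqref{flip} and homogeneity, $G_a=G^*/\ell(\eta)$ with $G^*$ constant and skew. At $k=0$ the equation says that $G^*$ commutes with $\Gamma$. By Lemma \ref{convex}, $G^*=0$. This contradicts Step 1.
\end{proof}

\subsection{Proof of Proposition \ref{rigid}}
\emph{Step 1. Rationality.} Equation \eqref{E0} determines $\theta(\zeta)a$ modulo $K(\zeta)$. By (N2), the remaining component is determined by \eqref{E1} with the other legs held fixed. The same fixed legs can be used for any two balls, since the condition on them is Zariski open. So $\theta$ is a single rational function on each component of $Z$, and \eqref{E0} and \eqref{E1} hold for all generic complex legs.

\emph{Step 2. Removal of the references.} Let $\dot\cM_j$ be the variation of $\cM_j$ under $(\delta,\theta)$. Let $g$ be the form $a\cdot\partial_\tau P\,b=-2\rho\tau\,a\cdot b$ on $K(\zeta)$, and let $\dot g$ be its variation. By \eqref{E0}, the vectors $a+\epsilon\theta a$ span the kernel of $P+\epsilon\delta P$ modulo $\epsilon^2$. In terms of these vectors, the polar part of $(P+\epsilon\delta P)^{-1}$ is $(g+\epsilon\dot g)^{-1}/(\tau-\tau(\xi))$.

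Take in \eqref{E1} the residue described after Lemma \ref{edges}. The shorter form factor has zero variation, and by (N2) its values span $K(I)^*$. For admissible legs and $3\le j\le10$, we obtain
\begin{equation}\label{Y}
\dot\cM_j(a_1,a_2,\dots)=\cM_j(Ya_1,a_2,\dots),\qquad Y(\zeta)=\theta(\zeta)-\theta(-\zeta)+(g^{-1}\dot g)(-\zeta).
\end{equation}
Here $Y(\zeta)$ is an endomorphism of $K(\zeta)$.

We show that $Y$ is a constant scalar. On $Z_0$ it is a scalar function $y$. For $j=3$, the symmetry of $\dot\cM_3$ shows that $Y$ has the same effect on each of the three arguments of $\cG$. So on a good component, with $\zeta_3\in Z_0$, the number $y(\zeta_3)$ equals an eigenvalue $y_1(\zeta_1)$ of $Y(\zeta_1)$ and an eigenvalue $y_2(\zeta_2)$ of $Y(\zeta_2)$. If $y$ were not constant, a level set in $\mathcal R$ would have dimension four. It would be open in the product of level surfaces of $y_1$ and $y_2$. These would be resonance surfaces with sum in $Z$, contrary to Lemmas \ref{geom} and \ref{good}. So $y$ is constant, and Lemma \ref{good} gives $Y=y$ everywhere.

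\emph{Step 3. Proof of} (a). The solutions are preserved by scaling of $\zeta$ and by conjugation. Taking Laurent coefficients in the scaling parameter, we may assume that $\theta$ is real and homogeneous of some degree $d$. It maps $K$ to $K$, and \eqref{Y} reads $\theta+(-1)^d\theta^T=y$. So $\theta$ is diagonalizable at real points.

Insert eigenvectors in \eqref{E1}. By (N2), each eigenvalue at one leg is minus a sum of eigenvalues at other, independent legs. So the eigenvalues are locally constant. If $d\ne0$, they vanish and $\theta=0$. If $d=0$, then $\theta-y/2$ is skew with constant imaginary eigenvalues, and $\theta\cdot\cG=y\cG$ forces the real number $y$ to vanish. It remains to exclude that $\theta$ has eigenvalues $\pm i\alpha\ne0$ on a double component, with $\theta\cdot\cG=0$ on shell.

In that case Lemma \ref{convex} gives $\Gamma(\xi)=(\xi\cdot S\xi)I\pm(D\xi)(D\xi)^T$, with $S>0$ and a real matrix $D$ of rank at least two. On the double component, $\theta$ is a rational multiple of $D\xi\times$. So $D\xi\cdot D\xi$ is a square in the function field of $\tau^2=\xi\cdot S\xi$. Hence $D^TD=\kappa S$, and $1\pm\kappa>0$. Taking a trace in the symmetry of $a\cdot\Gamma(\xi)a$ gives
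\[
(3\pm\kappa)S-(\tr S)I=\pm DD^T .
\]
Since $DD^T$ has the eigenvalues of $\kappa S$ and $3\pm\kappa>\kappa$, the matrix $S$ is scalar. The symmetry now shows that $D$ is symmetric, with $D^2$ scalar. If $D$ were a multiple of $\operatorname{diag}(1,1,-1)$, we would have $\bC e:e=0$ for $e=\operatorname{diag}(1,0,1)$. So $\bC$ is isotropic, and $\theta$ is a multiple of $\tau^{-1}\xi\times$.

The identity $\theta\cdot\cG=0$ survives averaging over rotations of the material, so we may assume \eqref{iso}. Consider real resonances of a $P$-wave with two $S$-waves. Let $w$ be the cosine of the angle between the two $S$ wave vectors, and put $\beta=\mu/(\lambda+2\mu)$. Then $w$ ranges over $[-1,2\beta-1]$. For unit vectors, with both $S$ polarizations in the plane of propagation or both normal to it, $\cG$ has the values (compare \cite{dHUW,UZ21})
\begin{align*}
\cG_\parallel&=(\lambda+2\mu+\mathscr B+\tfrac{\mathscr A}2)w^2-(\mu+\mathscr B+\tfrac{\mathscr A}2)(1-w^2),\\
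\cG_\perp&=(\lambda+\mathscr B)w+(2\mu+\tfrac{\mathscr A}2)\frac{2w+(1-\beta)(1-w)}{2\beta}.
\end{align*}
The identity says that $\cG_\parallel=\cG_\perp$. One is even in $w$ and the other is affine, so both are constant. At $w=-1$ they are opposite, so both vanish. Then $\lambda+\mu=0$, which is impossible. This proves (a).

\emph{Step 4. Reduction to a null Lagrangian.} Assume \eqref{delta}. By (a), $\theta$ is unique, hence real and homogeneous of degree zero. Replace $\delta$ by $\delta-y\cL$. Then \eqref{Y} gives
\begin{equation}\label{three}
\eqref{E0},\qquad\dot g=0,\qquad\dot\cM_j=0\quad(3\le j\le10).
\end{equation}
These linear relations are invariant under time reversal, so they hold for the even parts of $\delta$ and $\theta$. Passing to the even part replaces $M$ by its block diagonal part $\operatorname{diag}(m_0,M')$. It turns $\theta$ into a rational matrix $\theta(\xi)$, defined on each eigenspace of $\Gamma(\xi)$.

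For any constant matrix $\Theta$, the pair $(D\cL(\partial u)[\Theta\,\partial u],-\Theta)$ also satisfies \eqref{three}, since it comes from a linear change of $u$. Add such a pair, with $\Theta$ scalar, to remove the kinetic term from $\delta$. Now \eqref{E0} says that $\delta P=\rho[\theta,\Gamma]$. Since $\delta P$ is symmetric, $\theta+\theta^T$ commutes with $\Gamma$, and $\dot g=0$ shows that it vanishes. By Lemma \ref{poles}, $\theta$ is constant. After adding another such pair, we have $\theta=0$, and $\delta$ consists of the terms of degrees $2,\dots,N$ of
\[
V=\delta W+\partial_HW-yW+DW(U)[\Theta U-UM'],\qquad\Theta\text{ conformal}.
\]

The quadratic part of $V$ is a null Lagrangian, since $\delta P=0$. The cubic part vanishes on shell. By Lemma \ref{divide} and a count of degrees, it vanishes whenever $\sum\xi_i=0$, so it is null too. Null Lagrangians do not contribute to amplitudes. Inductively, for $4\le j\le10$, the form $D^jV(0)$ vanishes on $(a_l\otimes\xi_l)$ for admissible legs. We show that it is then zero.

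Take a generic hyperplane $\tau=v\cdot\xi$. Its intersection with $Z$ is a projective plane curve that contains no line. Any $j\ge4$ generic points of this curve can be scaled to an admissible tuple. Moreover, the matrices $a\otimes\xi$ with $a\in K(v\cdot\xi,\xi)$ span all matrices. Indeed, if $a\cdot A\xi=0$ for all of them, then $P(v\cdot\xi,\xi)^{-1}A\xi$ has no poles and has degree $-1$, so $A=0$. We conclude that
\[
V\in\cN+O(|U|^{11}).
\]

\emph{Step 5. Use of frame indifference.} Let $sI=\sym\Theta$ and $H_1=H+M'-\Theta$. Then
\[
V=\partial_{H_1}W+V_0,\qquad V_0=\delta W-yW+DW(U)[F(s-M')],
\]
and $V_0$ is invariant under rotations acting on $F$ from the left. Each generator of this action preserves $\cN$ and lowers the order of vanishing at $U=0$ by at most one. The Casimir operator equals $0$ on $V_0$ and $-2$ on $\partial_{H_1}W$, and it has only these two eigenvalues on $\cN$. Therefore
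\[
V_0=c_0+p\det F+O(|U|^9),\qquad\partial_{H_1}W\in\cN+O(|U|^9).
\]
The linear term of the first relation gives $\sym(s-M')=p\,e_*$.

Skew matrices and products of two skew matrices span all matrices. Applying at most two generators to the second relation, we get $\partial_{a\otimes n}W\in\cN+O(|U|^7)$ for all $a$ and all $n$ in the row space of $H_1$. So $\partial_{a\otimes n}\partial_{b\otimes\xi}W\in\cN+O(|U|^6)$. On the part of this expression that is symmetric and trace-free in $(a,b)$, the Casimir operator equals $-6$. Hence that part vanishes at $U=0$, which says that $\Gamma(n,\xi)$ is scalar. By Lemma \ref{convex}, $H_1$ is zero or equals $a\otimes n$ with $n$ degenerate. This proves (b).

If $H=0$, then $a\odot n+p\,e_*=0$. Since $\varepsilon_1+\varepsilon_2>0$ in Lemma \ref{convex}, we get $p=0$ and $a=0$. Thus $M'=\Theta$. Suppose that the time column of $M$ is zero, and let $(0,m)$ be its time row. The odd part of \eqref{E0} gives $a\cdot\Gamma(m,\xi)a=0$ for all eigenvectors $a$ of $\Gamma(\xi)$. So $\tr\Gamma(m,\xi)=0$ for all $\xi$, and $m=0$. If $M=0$, then $\Theta=0$ and $\delta_0=y\cL$ up to degree four. Finally, $\dot g=0$ gives $a\cdot\theta a=0$, first for generic simple legs and then by continuity. This proves (c).\qed

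\subsection{A quantitative version}
Consider finite sets $\mathcal B\subset\bigcup B_l$ that contain the centres, and the homogeneous equations for the legs over $\mathcal B$. By (N2), a solution is determined by its values over the centres. Choose $\mathcal B$ so that the space of solutions has the least dimension. Each solution then extends to all legs, so it is zero by Proposition \ref{rigid}(a). This injectivity persists for nearby materials and references.

For $\Xi\in\prod B_l$, consider \eqref{E0} and \eqref{E1} over $\mathcal B$ and the points of $\Xi$. By (N2), this finite system is again injective in $\theta$. Measure its residual by summing squares over orthonormal eigenbases of the matrices $\Gamma(\xi)$. The result is independent of the bases and continuous in all parameters, because limits of eigenbases are eigenbases. Let $\Res(\delta,\dot b)$ be the maximum over $\Xi$ of the norm of the least squares residual. It is continuous and semialgebraic in the material, the references, $\delta$ and $\dot b$. If it vanishes, the solutions for different $\Xi$ fit together, and Proposition \ref{rigid} applies.

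The \L ojasiewicz inequality \cite[Corollary 2.6.7]{BCR} states that $|g|\le C|f|^\alpha$ for some $\alpha>0$ if $f,g$ are continuous semialgebraic functions on a compact semialgebraic set and $f=0$ implies $g=0$. So for $H=0$, for $M$ with zero time column, and for bounded $(\delta_0,M,\dot b)$, we have
\begin{gather}
\operatorname{dist}\big(M,\{\operatorname{diag}(0,M'):M'\text{ conformal}\}\big)\le C\Res^\alpha,\label{L1}\\
\big|\delta_0-(\delta\rho/\rho)\cL\big|_{\deg\le4}+|a\cdot\theta a|\le C(\Res+|M|)^\alpha,\label{L2}
\end{gather}
uniformly for nearby materials and references. In \eqref{L2}, $\theta$ is the least squares solution and $a$ is a unit polarization over $B_1$ on a fixed simple sheet.

\section{High frequency solutions}\label{s:waves}

Let $\cL,\cL'$ be the Lagrangians of two materials that agree on a ball $\{\psi<0\}\Subset\Omega$. Take $\psi$ quadratic, and fix a boundary point $x_*$ of the ball, with $\nu=\nabla\psi(x_*)$ a unit vector. Put
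\[
\vartheta=\psi+|x-x_*|^2,\qquad O_a=\{\vartheta<a\}.
\]
For $a>0$ this is a ball containing $x_*$, and $|x-x_*|<\sqrt a$ on $O_a\cap\{\psi\ge0\}$. We apply Section \ref{s:rigid} to $\cL(x_*)$ and $\nu$. All waves are studied within distance $O(r)$ of a point $(t_0,x_*)$. The number $r$ is small and fixed, and $a\le a_0\ll r^2$.

The notation $O(\sigma^{j+})$ means $O(\sigma^{j+\gamma})$ for some $\gamma>0$. Exponents in conclusions depend on those in the hypotheses, but not on the implied constants. We consider Lagrangians $\cL_i=W_i(t,x,\nabla u)-\frac12\rho_i(x)|\partial_tu|^2$, $i=1,2$, with terms of degrees $2,\dots,N+1$. They are bounded in $C^\infty$ and depend, as may $a$, on a parameter $\sigma\to0$. We assume:
\begin{itemize}
\item[(A1)] $\cL_1=\cL+O(\sigma^{0+})$ and $\cL_2=\cL'+O(\sigma^{0+})$ in these degrees, and $\cL_1=\cL_2$ for $\psi\le0$.
\item[(A2)] $\cL_2-\cL_1=O(\sigma)$, with all derivatives, for $x\in O_a$.
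\item[(A3)] For at most $N+1$ sources supported in $\{\psi<0\}$ near $(t_0,x_*)$, the two values of \eqref{pair} differ by $O(\sigma^{1+})\prod\|f_l\|_{C^k}$, with $k$ fixed.
\end{itemize}
We take $h=\sigma^\gamma$ with $\gamma$ so small that the finitely many negative powers of $h$ below are absorbed by $\sigma^{0+}$. Errors $O(h^\infty)$ are then $O(\sigma^\infty)$. By Taylor's formula, (A2) also holds on $O_{a+\sqrt h}$. Put $R=h^{-1/100}$.

\subsection{Propagation estimates}
All families of functions are bounded by powers of $h^{-1}$. A family has \emph{frequencies in} a set if its space-time Fourier transform is $O(h^\infty)$, and rapidly decreasing, outside $h^{-1}$ times that set. Here $P$ is the linear operator of $\cL_1$ or $\cL_2$, or that of $\cL$ frozen near $x_*$. Its forward and backward inverses are $P_\pm^{-1}$.

We use finite speed of propagation, and also its standard phase space version. Given a neighbourhood of a real characteristic covector $\zeta$ at $x_*$, the waves $P_\pm^{-1}f$ have frequencies in it for times $O(r)$, provided that $r$ is small, $f$ is supported within $O(r)$ of $(t_0,x_*)$, and $f$ has frequencies close enough to $\zeta$. This holds for symmetric hyperbolic systems with arbitrary multiplicities \cite[Chapter 2]{Iv}, after the roots near $\tau$ are decoupled from the others \cite{Ta}. If the frequencies of $f$ avoid the characteristic set, then $P_\pm^{-1}f$ is given modulo $O(h^\infty)$ by an elliptic parametrix, which is local up to distance $hR$.

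\begin{lemma}\label{oneway}
Let $\ell=\vartheta$ or $\ell=\vartheta-ct$, with $c>0$ small. If $u$ vanishes for early times and has frequencies near an incoming covector $\zeta$, then for every $b$
\[
\|u\|_{L^2(\ell<b,\ t<t_1)}\le C\|Pu\|_{L^2(\ell<b+hR^2,\ t<t_1+hR^2)}+O(h^\infty).
\]
The analogous statements hold after reversing $t$, $\vartheta$ or both, with the corresponding class of covectors.
\end{lemma}
\begin{proof}
Take $\tau<0$. The forms $dt\cdot\partial_\zeta P$ and $d\ell\cdot\partial_\zeta P$ are positive definite on $K(\zeta)$, since $\xi$ is close to a positive multiple of $\nu$. Put
\[
T=t+\log\big(1+e^{(\ell-b)/hR}\big)+\log\big(1+e^{(t-t_1)/hR}\big),\qquad\phi=|dT|^{1/2}e^{-T}.
\]
The weight $\phi$ varies on the scale $hR\gg h$. Let $\varepsilon$ be the radius of the frequency set. Then $(hD-\zeta)u$ is a convolution of $u$ with a kernel of $L^1$ norm $O(\varepsilon)$, which may be truncated at distance $hR$. Hence $\|\phi(hD-\zeta)u\|\le C\varepsilon\|\phi u\|+O(h^\infty)$, and likewise
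\[
\|\phi P(x_*,\zeta)u\|\le h^2\|\phi Pu\|+C(\varepsilon+r)\|\phi u\|+O(h^\infty).
\]
Integration by parts gives
\[
-h\,\Im\int e^{-2T}Pu\cdot\bar u=\int e^{-2T}\,\bar u\cdot\big(dT\cdot\partial_\zeta P(x_*,\zeta)\big)u+O(\varepsilon+r)\|\phi u\|^2+O(h^\infty).
\]
The previous inequality controls the part of $u$ orthogonal to $K(\zeta)$. We obtain $\|\phi u\|\le Ch\|\phi Pu\|+O(h^\infty)$, which implies the lemma.
\end{proof}

\subsection{Construction of the waves}
Fix $z_0=(t_0,x_0)$ with $x_0\in O_a$ and $\psi(x_0)\ge0$, and write $z=z_0+hs$, $s=(s^0,s')$.

\medskip\noindent\textbf{Focused waves.} Let $U(s)$ be a bounded solution of the equation frozen at $x_0$. Assume that its spectrum is near an incoming covector and that its Cauchy data are $O(h^\infty)$ for $|s'|\ge CR^2$. Apply the frozen operator to $\chi(s^0/R^2)U$, where $\chi$ is a smooth step function, and call the result $g$. Then $u=(P_+^{-1}-P_-^{-1})g$ solves the linear equation of $\cL_1$. The energy estimate gives
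\[
u=U+O(h^{1/2})\qquad\text{for }|s|\le R^4 .
\]
By Lemma \ref{oneway}, $u$ is $O(h^\infty)$ outside the set
\begin{equation}\label{cone}
\operatorname{sgn}(t-t_0)\big(\vartheta(x)-\vartheta(x_0)\big)\ge c|t-t_0|-hR^3 .
\end{equation}
Switching $u$ on between the times $t_0-2r$ and $t_0-r$ therefore produces it, modulo $O(h^\infty)$, from a source in $\{\psi<0\}$. Outgoing backward waves are obtained by time reversal.

Given a leg $(\zeta,a)$ at $x_0$, cut off $ae^{i\xi\cdot s'}$ at distance $R^2$ and project it on the group of roots near $\tau$. This gives a solution $U$ equal to $ae^{i\zeta\cdot s}+O(h^\infty)$ for $|s|=O(R)$. No simplicity of the eigenvalue is needed.

\medskip\noindent\textbf{Reference pulses.} The roots near $\omega_1,\dots,\omega_4$ are simple, so geometrical optics applies to them. For $\cL$, choose phases of the form $\tau_it+\psi_i(x)$ with differential $\omega_i$ at $x_*$, and real amplitudes that do not vanish near $(t_0,x_*)$. Use their values on $\psi=-2r$ as initial data for both $\cL_1$ and $\cL_2$. Call the resulting phases $\varphi_i^{(1)}$ and $\varphi_i^{(2)}$. For $z_*=z_0+hs_*$ and $j=1,2$, form the pulses
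\[
\int\chi_i(c)\,e^{ic(\varphi_i^{(j)}(z)-\varphi_i^{(1)}(z_*))/h}\,\mathbf b_i^{(j)}(z;h/c)\,dc,
\]
where $\mathbf b_i^{(j)}$ is the full amplitude and $\chi_i$ equals one near the required value of $c_i$. A cutoff in $\psi$ shows that these pulses are produced by the same sources in $\{\psi<0\}$ for $j=1,2$. The outgoing pulse serves as $v$ in \eqref{pair}.

The function $\vartheta$ is monotone along the rays. By (A2), the two sets of phases and amplitudes therefore differ by $O(\sigma)$ in $C^\infty$ over $O_{a+\sqrt h}$. Define
\[
\Phi=(\varphi^{(2)})^{-1}\circ\varphi^{(1)}=\mathrm{id}+X .
\]
Then $X=O(\sigma)$ in $C^\infty$ there, and $X=0$ for $\psi\le0$. Pull back the action of $\cL_2$ and all its waves by $\Phi$, so that the reference phases coincide. Let $\delta$ be the difference of the two Lagrangians at $z_0$ after this pull-back, and let $\dot b_i$ be the differences of the leading amplitudes. Then
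\begin{equation}\label{pull}
\delta=\cL_2-\cL_1+X\cdot\partial_z\cL+(\Div X)\cL-D\cL(\partial u)[\partial u\,\partial X]+O(\sigma^{1+}).
\end{equation}

\subsection{Consequences of the integral identity}

\begin{proposition}\label{local}
For the material $\cL(x_0)$, with the references given by the pulses at $z_0$, we have $\Res(\delta,\dot b)=O(\sigma^{1+})$.
\end{proposition}
\begin{proof}
Fix $\Xi$. Realize orthonormal eigenbases over $\mathcal B$ and $\Xi$ by focused waves, and use the same sources for $\cL_2$. Work in the variable $s$, with the waves normalized to have size one. Let $k_A$ be the difference between the pulled back wave $u_A$ of $\cL_2$ and that of $\cL_1$.

Before the pull-back, the difference of two linear waves solves $P_2k=(P_1-P_2)u$. So Lemma \ref{oneway} and (A2) give $k_l=O(h^{-C}\sigma)$ near $z_0$, with $C$ fixed. By (N1), the composite waves in \eqref{pair} are given by elliptic parametrices, and the same bound holds for them. Products of two differences are thus $O(h\sigma)$.

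Let $m_j$ be the supremum on $|s|\le jR$ of the $k_l$ belonging to free legs. On such a ball, the coefficients and waves of $\cL_1$ differ from their frozen values by $O(h^{1/2})$. The difference of the Lagrangians is $\delta+O(h^{1/2}\sigma)$. The differences of the reference pulses are the frozen pulses with polarizations $\dot b_i$, up to $O(h^{1/2}\sigma)$. All functions are band limited. Derivatives, and the inverse of the frozen $P$ away from $Z$, therefore act by convolution with Schwartz kernels. It follows by induction in \eqref{rec} that each $k_A$ equals the first variation of the frozen recursion, up to $O(h^{1/2}(\sigma+m_j))$, on the ball $|s|\le(j-j_0)R$. Here $j_0$ is independent of $j$ and $h$.

The integrand of \eqref{pair} involves all four pulses, so it is $O(h^\infty)$ for $|s-s_*|>R$. Subtract the two identities and use (A3). Integration in $s$ fixes the $c_i$ by $\sum c_i\omega_i=-\sum\zeta_l$, where $\chi_i=1$, and evaluates the resulting Fourier multipliers at $s_*$. The point $s_*$ is arbitrary. Together with the linear wave equations, this gives a constant coefficient system for $\kappa=(e^{-i\zeta_l\cdot s}k_l)_l$:
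\begin{equation}\label{sys}
\mathbf A(D_s)\kappa=\mathbf f+O\big(h^{1/4}(\sigma+m_j)\big),\qquad|s|\le(j-j_0)R,
\end{equation}
after $j_0$ is increased. The vector $\mathbf f=O(\sigma)$ is constant, the symbol $\mathbf A$ is smooth near $0$, and $\mathbf A(0)\theta=\mathbf f$ is exactly the system \eqref{E0}, \eqref{E1} over $\mathcal B$ and $\Xi$.

The matrix $\mathbf A(0)$ is injective, uniformly in $x_0$, in $\Xi$ and in the bases. If $r$ is small, $\mathbf A$ has a smooth left inverse on the frequencies of $\kappa$. Applying it gives $m_{j-j_0-1}\le C\sigma+Ch^{1/4}m_j$. Finitely many iterations give $m_j=O(\sigma)$ for every fixed $j$. Applying the left inverse once more, we see that $\kappa$ is a constant plus $O(h^{1/4}\sigma)$. By \eqref{sys}, this constant has residual $O(h^{1/4}\sigma)$.
\end{proof}

\begin{remark}\label{fifth}
A simple free leg may instead be realized by a geometrical optics solution with real leading amplitude $a$. Its component of $\kappa$ has imaginary part $a\,\delta\varphi/h+O(h\sigma)$, where $\delta\varphi$ is the difference of phases after the pull-back. So $\delta\varphi=O(h\sigma)$. The real part then shows that the difference of leading amplitudes is $\theta a+O(\sigma^{1+})$, where $\theta$ is the least squares solution.
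\end{remark}

\begin{proposition}\label{top}
Let $5\le j\le N+1$. If $\cL_2-\cL_1=O(\sigma^{1+})$ over $O_a$ in all degrees below $j$, then the same holds in degree $j$.
\end{proposition}
\begin{proof}
By interpolation with (A2), the hypothesis holds with all derivatives, and hence on $O_{a+\sqrt h}$. Choose $\gamma$ small with respect to the new exponent. Use $j-1$ incoming focused waves and one outgoing focused wave, whose frozen solutions $U_l$ have Schwartz data independent of $h$.

By \eqref{cone}, each wave stays over $O_{a+\sqrt h}$ between its source and $z_0$. By the energy estimate, the same source produces for $\cL_2$ the wave focused with the same $g$, up to $O(\sigma^{1+})$. Near $z_0$ the two waves differ by $O(\sigma^{1+})$. The sets \eqref{cone} for incoming and outgoing waves, together with finite speed of propagation, confine both integrals \eqref{pair} to $|s|\le CR^3$, up to the same error. There all terms cancel up to $O(\sigma^{1+})$, except the single vertex of degree $j$. With $V=D^j(W_2-W_1)$ at $z_0$, we obtain
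\begin{equation}\label{topint}
\int V[\nabla U_1,\dots,\nabla U_j]\,ds=O(\sigma^{1+}).
\end{equation}

Applying \eqref{cone} to the frozen equation, for all small $h$, shows that the integrand decays rapidly, uniformly in $x_0$. So \eqref{topint} is a linear functional of $V$ that depends continuously on $x_0$. It remains to find finitely many such functionals that are jointly injective at $x_*$.

Since $j\ge5$, any $j$ generic real characteristic directions of the required kinds satisfy a linear relation with nonzero coefficients. Concentrate the spectra of the $U_l$ at the corresponding covectors. If all the functionals vanish on $V$, we get $V[a_1\otimes\xi_1,\dots,a_j\otimes\xi_j]=0$ for all eigenvectors $a_l$ and all generic $\xi_l$ near $\nu$. Hence $V=0$. A finite subfamily suffices, and it is chosen before $r$.
\end{proof}

\section{Proof of the main theorem}\label{s:proof}

By Zorn's lemma there is a maximal open set $E\supset\Omega_0$ on which the data agree. By Lemma \ref{start}, the materials agree on $E$. Suppose that $E\ne\Omega$. Then there is a ball $\{\psi<0\}\subset E$, with closure in $\Omega$, that touches $\partial E$ at a point $x_*$. We shall show that the data agree on $E\cup O_a$ for some $a>0$. This contradiction proves the theorem.

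\subsection{Determination of $\rho$ and of the constants of order at most $N+1$}
Let $\cL_1,\cL_2$ be the two Lagrangians truncated at degree $N+1$. Let $m(a)$ be the supremum over $O_a$ of the differences of their coefficients. Then $m(a)\to0$ as $a\to0$. Suppose that $m(a)>0$ for all $a>0$. For any fixed $\varepsilon>0$, interpolation on the balls $O_a$ gives (A2) with $\sigma=m(a)^{1-\varepsilon}$. Conditions (A1) and (A3) hold without errors. So the exponents below do not depend on $\varepsilon$.

Here $X$ is independent of $t$. By \eqref{pull}, $\delta$ has the form \eqref{delta} with $H=0$ and $M=\partial X$, up to $O(\sigma^{1+})$. Divide by $\sigma$ and apply Proposition \ref{local} and \eqref{L1}. Writing $X=(X^0,X')$, we find that $\nabla X^0$ and the trace-free part of $\sym\nabla X'$ are $O(\sigma^{1+})$ on $O_a$. By interpolation, so are their derivatives. In three dimensions, the third derivatives of $X'$ are linear combinations of second derivatives of this trace-free part. Since $X=0$ for $\psi<0$, we get $X=O(\sigma^{1+})$ in $C^\infty(O_a)$.

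Now \eqref{L2} gives, with $y=\rho_2/\rho_1-1$,
\[
\cL_2=(1+y)\cL_1+O(\sigma^{1+})\quad\text{on }O_a,\text{ in degrees at most four}.
\]
Consider the simple wave of Remark \ref{fifth}. Its transport equation says that the current $a\cdot\partial_\zeta P(x,d\varphi)a$ is divergence free. Multiplying the Lagrangian by $1+y$ therefore preserves the phase and multiplies the amplitude by $(1+y)^{-1/2}$. So $\theta a=-\frac12ya+O(\sigma^{1+})$. The second term in \eqref{L2} gives $y=O(\sigma^{1+})$.

Applying Proposition \ref{top} for $j=5,\dots,N+1$, we arrive at
\[
m(a)\le C_\varepsilon\,m(a)^{(1-\varepsilon)(1+\gamma')},
\]
with $\gamma'>0$ independent of $\varepsilon$. For small $\varepsilon$ this is impossible as $a\to0$. Hence $m(a)=0$ for all small $a$.

\subsection{Determination of the waves in $O_a$}

\begin{lemma}\label{ucp}
The following holds if $a$ is small. Let $w$ be a smooth solution of $Pw=0$ on $\R\times O_a$ that vanishes for early times and has polynomial growth in $t$. Suppose that $\sym\nabla w$ has at every point the form in Proposition \ref{rigid}\textup{(b)}. If $w=0$ for $\psi<0$, then $w=0$.
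\end{lemma}
\begin{proof}
After a Laplace transform, $\rho s^2w=\nabla\cdot\bC e$ with $e=\sym\nabla w$.

If there is no degenerate vector at $x_*$, there is none nearby, and $e=p\,e_*$. Then $\rho s^2w=\nabla p$ and $\nabla\cdot(\rho^{-1}\nabla p)=s^2(\tr e_*)p$. Scalar unique continuation gives $p=0$, and so $w=0$.

Otherwise, the linear map that takes $n$ to the trace-free part of $\Gamma(x;n,\cdot)$ has a one-dimensional kernel at $x_*$. Let $n(x)$ be its smooth unit singular vector for the least singular value. Any degenerate vector near $x_*$ equals $\pm n(x)$. Put $c=\bC(n\otimes n):(n\otimes n)$ and $S=I-c\,\bC_0e_*$. By Lemma \ref{convex}, at every point
\[
\bC e=c\,\bC_0e+pS,\qquad p=T:e,
\]
where $T(x)$ is any smooth symmetric matrix with $Tn=0$ and $T:e_*=1$. Since $\nabla\cdot\bC_0e=\Delta w$, we get
\begin{equation}\label{couple}
c\Delta w+S\nabla p=A_1w,\qquad c\Delta p+(TS):\nabla^2p=A_2w,
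\end{equation}
where $A_j$ has order $j$. The second equation follows by applying $T:\nabla$ to the first.

We choose $T$ so that the operator acting on $p$ is elliptic. At $x_*$ we have $S=\operatorname{diag}(S_1,S_2,0)$ with $S_1=2+2c\varepsilon_2$ and $S_2=2+2c\varepsilon_1$. We may assume $\varepsilon_1\ge\varepsilon_2$, so that $\varepsilon_1>0$. For $T=\operatorname{diag}(t_1,t_2,0)$ we need $t_1\varepsilon_1+t_2\varepsilon_2=1$ and $c+t_iS_i>0$. If $S_1\ge0$, take $(t_1,t_2)=(1/\varepsilon_1,0)$. If $S_1<0$, put $\alpha=c\varepsilon_1$ and $\beta=-c\varepsilon_2$, so that $\alpha>\beta>1$. For $t_i=-c/S_i$ we have
\[
t_1\varepsilon_1+t_2\varepsilon_2=\frac\alpha{2(\beta-1)}+\frac\beta{2(\alpha+1)}\ge\Big(\frac{\alpha\beta}{(\beta-1)(\alpha+1)}\Big)^{1/2}>1 .
\]
Dividing the $t_i$ by the left side gives the required $T$, which we extend smoothly.

For a real second order elliptic operator $A$ and a function $\ell$ with $d\ell\neq0$, the Carleman estimate with two large parameters \cite{LR} gives
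\[
\sum_{j\le2}\beta^{1/2}(\tau\beta)^{3/2-j}\|e^{\tau e^{\beta\ell}}\nabla^ju\|\le C\|e^{\tau e^{\beta\ell}}Au\|,\qquad\beta\ge\beta_0,\quad\tau\ge\tau_0(\beta),
\]
for $u$ with small support on which $|\beta\ell|\le1$. Apply it to both equations in \eqref{couple}, and add the first estimate to $(\tau\beta)^{-1/2}$ times the second. For large $\beta$ the coupling terms are absorbed. So $(w,p)$ has unique continuation across every smooth hypersurface near $x_*$, and $w=0$.
\end{proof}

From now on $a>0$ is fixed, with $m(a)=0$ and such that Lemma \ref{ucp} holds. For a real source that is a polynomial in $\epsilon$ without constant term, write $u^{(i)}=\sum\epsilon^ku_k^{(i)}$ for the two formal solutions.

\begin{proposition}\label{wave}
Suppose that the materials agree on $O_a$ up to degree $q+N$. Suppose that $u^{(1)}$ and $u^{(2)}$ agree on $\R\times E$ up to order $\epsilon^q$, and that so do their multilinear responses to additional sources in $\R\times E$. Then $u^{(1)}$ and $u^{(2)}$ agree on $\R\times O_a$ up to order $\epsilon^q$.
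\end{proposition}
\begin{proof}
By induction, we may assume agreement on $\R\times O_a$ below order $q$. Then $w=u^{(2)}_q-u^{(1)}_q$ solves $Pw=0$ there and vanishes for $\psi<0$.

Truncate both solutions at order $q$, and expand the Lagrangians about them, keeping the degrees $2,\dots,N+1$. The results $\cL_1,\cL_2$ satisfy (A1)--(A3) with $\sigma=\epsilon^q$. In degrees at most $N$,
\[
\cL_2-\cL_1=\sigma\,\partial_{\nabla w}W+O(\sigma^{1+})\quad\text{over }O_a .
\]
Apply Proposition \ref{local} at any $z_0$, divide by $\sigma$, and let $\epsilon\to0$ along a subsequence. By \eqref{pull}, the limit has the form \eqref{delta} with $H=\nabla w(z_0)$, and its residual is zero. Proposition \ref{rigid}(b) and Lemma \ref{ucp} give $w=0$.
\end{proof}

\subsection{Determination of the remaining constants}
Suppose that the materials agree on $O_a$ up to degree $q+N$, where $q\ge1$. Take a source $\epsilon f$ in $\R\times E$, with linear wave $v$. By Proposition \ref{wave}, the two solutions agree on $\R\times O_a$ up to order $q$. Expand the Lagrangians about their truncations as above. Over $O_a$, the difference is $O(\epsilon^{q+1})$ in degrees at most $N$. Its derivative of order $N+1$ is
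\[
\frac{\epsilon^q}{q!}D^{q+N+1}(W_2-W_1)(x,0)[\nabla v,\dots,\nabla v,\,\cdot\,,\dots,\cdot\,]+O(\epsilon^{q+1}).
\]
By Proposition \ref{top} with $\sigma=\epsilon^q$, the leading term vanishes. The real and imaginary parts of focused waves show that $\nabla v(z_0)$ can be any matrix. So the materials agree up to degree $q+N+1$. By induction they agree to all orders, on the same set $O_a$.

\subsection{Continuation of the data}
Consider multilinear responses for which each source is supported in $\R\times E$ or in $\R\times O_a$. Let $H_k$ be the statement that these responses agree on $\R\times E$ when at most $k$ sources are of the second kind. The statement $H_0$ holds.

Assume $H_k$. Take the source $\epsilon^bf+\epsilon f'$, with $f$ supported in $\R\times O_a$, $f'$ supported in $\R\times E$, and $b$ a large integer. Terms of order less than $b(k+1)$ contain $f$ at most $k$ times. By Proposition \ref{wave}, they agree on $\R\times O_a$. Since $b$, $f$ and $f'$ are arbitrary, polarization shows that all responses with at most $k$ sources in $\R\times O_a$ agree on $\R\times O_a$ as well. By Lemma \ref{recip}, we may exchange the place of observation with that of a source in $E$. This gives $H_{k+1}$.

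Hence all these responses agree on both $\R\times E$ and $\R\times O_a$. By a partition of unity, the data agree on $E\cup O_a$, contrary to the maximality of $E$. So $E=\Omega$, and Theorem \ref{main} follows from Lemma \ref{start} and continuity up to the boundary.\qed

\end{document}
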